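\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,yhmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\Dcap}{\wideparen{\mathcal D}}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\OL}{\widehat{\mathcal O}_{\Lambda}}
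\newcommand{\OC}{\mathcal O\mathbb C}
\newcommand{\OCL}{\mathcal O\mathbb C_{\Lambda}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}
\newcommand{\BdR}{\mathbb B_{\mathrm{dR}}}
\newcommand{\Bp}{\mathbb B_{\mathrm{pdR}}}
\newcommand{\MM}{\mathbb M}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\D}{\mathbf D}
\newcommand{\Dh}{\widehat{\mathbf D}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tX}{\widetilde X}
\newcommand{\proet}{\text{pro\'et}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Lotimes}{\otimes^{\mathrm L}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Rlim}{\mathrm R\!\varprojlim}
\newcommand{\isomap}{\xrightarrow{\ \cong\ }}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sp}{Sp}
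\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{A $p$-adic Riemann--Hilbert equivalence for all holonomic $\cD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-compact rigid-analytic variety over a $p$-adic field. We prove that the de Rham functor identifies the bounded derived category of holonomic $\cD_X$-modules with the category of constructible $\Bp$-complexes on the pro-\'etale site whose fibres at classical points are almost de Rham. The singularities may be irregular, and no Diophantine condition is placed on the exponents. The main new tool is a $p$-adic Simpson theorem for vector bundles with poles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

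\subsection{Background}

The theorem of Kashiwara~\cite{Ka} and Mebkhout~\cite{Me} makes two assertions about regular holonomic $\cD$-modules on a complex manifold. The de Rham functor is fully faithful on them, and its image has a description, constructibility, in which no differential equation appears. Irregular holonomic modules can be included once the growth of solutions is recorded as well~\cite{DK}.

Let $k$ be a complete discretely valued extension of $\QQ_p$ with perfect residue field, and let $X$ be a smooth rigid-analytic $k$-variety. Here the solutions of a differential equation live in period sheaves on the pro-\'etale site. Scholze~\cite[Theorem 7.6]{Sch} embeds filtered vector bundles with flat connection into $\BdR^+$-local systems. In the opposite direction, Liu--Zhu~\cite{LZ}, Diao--Lan--Liu--Zhu~\cite{DLLZ} and Bhatt--Lurie (see~\cite{Bh}) attach connections and $\cD$-modules to $p$-adic \'etale sheaves. Irregular singularities do not arise in this way.

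Wiersig~\cite[\S1.1]{W1} observes that the closest counterpart of the classical theorem would be a correspondence for holonomic modules over the sheaf $\cD_X$ of differential operators of finite order. He also points out an obstacle: analytic direct images from Zariski open subsets have essential singularities, so they are not coherent. He therefore works with the sheaf $\Dcap$ of Ardakov--Wadsley, and proves that an overconvergent solution functor is fully faithful on coadmissible $\Dcap$-modules. In~\cite{W2}, he proves full faithfulness for coherent $\cD_X$-modules with a good filtration. Neither theorem describes the essential image.

This article establishes the correspondence for holonomic $\cD_X$-modules, as an equivalence of categories. It covers irregular singularities. It also covers $p$-adic Liouville exponents, which the analytic theory of $p$-adic differential equations usually has to exclude.

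\subsection{Main result}

From now on, $X$ is quasi-compact and quasi-separated. As in~\cite{W2}, the coefficients come from Fontaine's almost de Rham periods~\cite{Fo}: we work with the sheaf $\Bp^+=\BdR^+[\log t]$ on $X_{\proet}$.

The target category is built in three steps; see \S\ref{subsec:constructible} for details.
\begin{itemize}
\item[(i)] A \emph{meromorphic local system} with poles along $f$ is a $t$-complete $\Bp^+$-module whose derived reduction modulo $t$ comes from a vector bundle over $\Oh[1/f]$. It is a local system where $f\neq0$, and its fibres vanish where $f=0$.
\item[(ii)] A complex is \emph{constructible} if, locally on $X$, it is obtained from meromorphic local systems by shifts, cones and direct summands. Inverting $t$ on morphisms gives the category $\D^b_c(X,\Bp)$.
\item[(iii)] A constructible complex is \emph{almost de Rham} if its fibres at classical points are almost de Rham Galois representations. For a meromorphic local system, this only asks that their Sen weights be integers.
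\end{itemize}

\begin{introthm}[\S\ref{sec:proof}]\label{thm:A}
The de Rham functor
\[
\DR\colon\D^b_{\hol}(\cD_X)\longrightarrow\D^b_c(X,\Bp)
\]
is fully faithful. Its essential image consists exactly of the almost de Rham complexes.
\end{introthm}

The functor extends Scholze's horizontal sections functor. It is compatible with tensor products, inverse images and cohomology, and it turns the standard t-structure into a perversity condition on the fibres (Corollary~\ref{cor:complements}). In particular, every almost de Rham meromorphic local system comes from a unique meromorphic connection (Corollary~\ref{cor:hilbert}). This is a $p$-adic form of Hilbert's 21st problem with irregular singularities.

\begin{remark}
As in~\cite{W1,W2}, the coefficients form a period sheaf, not a constant field. We use formal periods and record meromorphic growth, in the spirit of the tempered solutions of~\cite{DK}. Theorem~\ref{thm:A} does not describe the image of the overconvergent functor of~\cite{W1} on coadmissible $\Dcap$-modules. We also do not compare the direct images on the two sides, apart from global cohomology.
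\end{remark}

\subsection{Proof of Theorem~\ref{thm:A}}

Full faithfulness is the easier half. We obtain it from a reconstruction functor, following the Morita-theoretic strategy of Prosmans--Schneiders~\cite{PS} and Wiersig. The use of $\log t$ to remove arithmetic cohomology is also taken from~\cite{W1}. The new content is essential surjectivity, which rests on the following result. Let $K$ be the completed cyclotomic extension of $k$, and put $\OC=\gr^0\OB$.

\begin{introthm}[\S\ref{sec:poles}]\label{thm:B}
Let $X=\Sp A$ be a small affinoid, let $0\ne f\in A$, and let $\cV$ be a meromorphic bundle on $X_{\proet}$ with poles along $f$. Then $H(\cV):=(\cV\otimes_{\Oh}\OC)(X_K)$ is a finite projective $A_K[1/f]$-module, and
\[
H(\cV)\otimes_{A_K}\OC\isomap\cV\otimes_{\Oh}\OC\qquad\text{over }X_K.
\]
\end{introthm}

For $f=1$, this is the $p$-adic Simpson theorem of Liu--Zhu~\cite{LZ} and Min--Wang~\cite{MW}. A logarithmic version is in~\cite{DLLZ}. Those proofs start from a Galois cocycle which is close to the identity in a Banach algebra. With poles of arbitrary order, no such cocycle is given. We instead apply the known theorem where $f\ne0$, and prove that Tate's normalised traces grow at most like a power of $|f|^{-1}$. The estimate is made on discs of radius comparable to $|f|$. There it follows from a version of the Ax--Sen--Tate argument for norms on vector spaces, cf.~\cite{Ax,Ta}.

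Now let $\cF$ be constructible and almost de Rham. Theorem~\ref{thm:B} translates $\cF/t$ into a complex of $A_K$-modules with Galois action. These modules are not finitely generated, so their fibres need not control them. A Baire category argument, together with descent of Galois-stable ideals, shows that the fibres at classical points do suffice. We conclude that $\cF/t$ is an extension of Tate twists of complexes defined over $X$. Finitely many changes of lattice move all twists to weight zero, and then $\cF$ comes from a complex of $\cD_X$-modules. That complex is holonomic by a form of Bernstein's criterion. The last step is close to Deligne's theory of constructible crystals, for which see~\cite{LS}.

\subsection{Structure of this article}

In \S\ref{sec:periods}, we collect the facts on period sheaves that we use, and define constructible complexes. The de Rham functor and its full faithfulness are the subject of \S\ref{sec:DR}. We prove Theorem~\ref{thm:B} in \S\ref{sec:poles}, the fibrewise criterion in \S\ref{sec:fibres}, and Theorem~\ref{thm:A} in \S\ref{sec:proof}. Appendix~\ref{app} contains the algebra of holonomic modules.

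\subsection{Notations and conventions}

$C$ is the completion of an algebraic closure of $k$, normalised by $|p|=1/p$. We let $K\subseteq C$ be the completion of $k(\mu_{p^\infty})$, put $\Gamma=\Gal(k(\mu_{p^\infty})/k)$, and write $\chi$ for the cyclotomic character. For an affinoid $k$-algebra $A$, set $A_K=A\widehat\otimes_kK$.

The variety $X$ has pure dimension $d$, and $\nu\colon X_{\proet}\to X$ is the projection to the analytic site. We omit $\nu^{-1}$ from tensor products. $C(S,-)$ denotes continuous functions on $S$. Derived categories are stable $\infty$-categories. A \emph{thick} subcategory is closed under shifts, cones and direct summands. A \emph{finite extension} of given objects is an object with a finite filtration whose graded pieces are among them.

\section{Period sheaves and constructible complexes}\label{sec:periods}

\subsection{Period sheaves}

We use the sheaves $\Oh$, $\BdR^+$ and $\OB^+$ of~\cite{Sch}. Let $\Lambda=\QQ_p[\ell]$, where $\ell$ stands for $\log t$ and $\sigma(\ell)=\ell+\log\chi(\sigma)$. We view $\Lambda$ as a union of $\widehat{\QQ}_p$-local systems on $X_{\proet}$, and set
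\[
\Bp^+=\BdR^+\otimes\Lambda,\qquad\OL=\Oh\otimes\Lambda,\qquad\OCL=\OC\otimes\Lambda.
\]

Call $X=\Sp A$ \emph{small} if it is connected and carries a map to the torus $\Sp k\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ which is a composite of rational embeddings and finite \'etale maps. Small affinoids form a basis of the topology. For such $X$, adjoining the $p$-power roots of the $T_i$ to $X_K\in X_{\proet}$ gives an affinoid perfectoid $\tX$ with
\[
R:=\Oh(\tX)=\widehat{\bigoplus}_{\alpha}A_KT^\alpha,\qquad\alpha\in(\ZZ[1/p]\cap[0,1))^d.
\]
The Galois group $\Delta\cong\ZZ_p^d$ of $\tX\to X_K$ has generators $\gamma_1,\dots,\gamma_d$. The element $\gamma_i$ multiplies $T^\alpha$ by a $p$-power root of unity, which is non-trivial exactly when $\alpha_i\neq0$.

We use the following three facts for small $X$.
\begin{itemize}
\item[(P1)] Over $\tX$, one has $\OB^+=\BdR^+[[u_1,\dots,u_d]]$ with $u_i=T_i-[T_i^\flat]$. The filtration is $(t,u)$-adic, and $\partial_i=\partial/\partial T_i$ acts as $\partial/\partial u_i$. Moreover $\OC=\Oh[Y_1,\dots,Y_d]$ with $\gamma_i(Y_j)=Y_j+\delta_{ij}$. On $X_{\proet}$, there is an exact sequence
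\begin{equation}\label{eq:higgs}
0\to\Oh\to\OC\to\OC(-1)\otimes\Omega^1\to\dots\to\OC(-d)\otimes\Omega^d\to0.
\end{equation}
See~\cite[6.10--6.16]{Sch}.
\item[(P2)] $\RG(X_K\times S,\OC)=C(S,A_K)$ for profinite sets $S$. The complex $\RG(X,\OC(n))$ vanishes for $n\neq0$. For $n=0$, its cohomology is $A$ in degree $0$ and $A\log\chi$ in degree $1$. See~\cite[Proposition 6.16 and its proof]{Sch}.
\item[(P3)] Let $\cV$ be a finite locally free $\Oh$-module. The vectors in $\cV(\tX)$ on which $\Delta$ acts unipotently form a finite projective $A_K$-module $H$, and $R\otimes_{A_K}H=\cV(\tX)$. This is the local form of~\cite[Theorem 2.1]{LZ} if $\cV$ comes from a $\QQ_p$-local system, and of the arithmetic Simpson correspondence of~\cite{MW} in general.
\end{itemize}

\begin{lem}\label{lem:coh}
Let $X=\Sp A$ be small and $N\in\D^b(A)$.
\begin{itemize}
\item[(i)] $\RG(X,\OCL(n)\Lotimes_AN)$ equals $N$ for $n=0$ and vanishes for $n\neq0$.
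\item[(ii)] $\RG(X,\OL(n)\Lotimes_AN)$ equals $N$ for $n=0$ and vanishes for $n<0$.
\item[(iii)] $\RG(X,(\gr^n\OB^+\otimes\Lambda)\Lotimes_AN)=0$ for $n>0$.
\end{itemize}
\end{lem}

\begin{proof}
The ring $A$ has finite global dimension, and cohomology on $X_{\proet}$ commutes with filtered colimits. So we may take $N=A$. For (i), filter $\Lambda$ by degree and use (P2). The connecting map sends $a\ell^m$ to $ma\ell^{m-1}\log\chi$, so only $A\ell^0$ survives. Part (ii) follows from (i) and~\eqref{eq:higgs}. By (P1), the cokernel of the injection $\gr^n\OB^+\to\OC(n)$ has an exhaustive increasing filtration with graded pieces $\Oh(-m)\otimes\Sym^{n+m}\Omega^1$, $m\geq1$. Thus (iii) follows from (i) and (ii).
\end{proof}

\subsection{Constructible complexes}\label{subsec:constructible}

For $\cF\in\D(\Bp^+)$, multiplication by $t^n$ is a map $\cF(n)\to\cF$, whose cone we denote by $\cF/t^n$. The \emph{reduction} of $\cF$ is
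\[
\overline\cF:=\cF/t=\cF\Lotimes_{\Bp^+}\OL\in\D(\OL).
\]
We call $\cF$ \emph{complete} if $\cF=\Rlim\cF/t^n$. The complete objects form a category $\Dh(\Bp^+)$, on which reduction is conservative and preserves colimits.

\begin{defn}\label{defn:mero}
Let $X=\Sp A$ be small and $0\neq f\in A$. A \emph{meromorphic bundle} with poles along $f$ is an $\Oh[1/f]$-module $\cV$ whose restriction to every affinoid perfectoid object over $X_K$ is a direct summand of a finite free $\Oh[1/f]$-module. A \emph{meromorphic local system} with poles along $f$ is a complete $\cF$ with $\overline\cF\cong\cV\otimes\Lambda$ for such a $\cV$.
\end{defn}

In other words, $\cV$ is a compatible family of vector bundles on the schemes $\Spec\Oh(W)[1/f]$, for $W$ affinoid perfectoid. No extension of $\cV$ across $f=0$ is assumed.

\begin{defn}
A complete $\cF$ on $X_{\proet}$ is \emph{constructible} if $X$ is covered by small affinoids on each of which $\cF$ lies in the thick subcategory generated by the meromorphic local systems. The category $\D^b_c(X,\Bp)$ has the constructible complexes as objects, and the morphisms
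\begin{equation}\label{eq:isogeny}
\Hom(\cF,\cF')=\varinjlim_n\Hom_{\Bp^+}(\cF,\cF'(-n)).
\end{equation}
\end{defn}

The transition maps are multiplication by $t$. This imitates the passage from $\ZZ_\ell$-sheaves to $\QQ_\ell$-sheaves. Formula~\eqref{eq:isogeny} makes sense for all complete objects, and we call the resulting isomorphisms \emph{isogenies}. Examples are $t\colon\cF(1)\to\cF$ and, more generally, every map whose cone is killed by $t$.

For a classical point $x\in X$ and $\cG\in\D(\OL)$, let $\cG_x$ be the derived pullback of $\cG$ to the ringed site $(x_{\proet},\OL)$. On this site, $\OL$ is the Galois module $C[\ell]$. If $\cF$ is constructible, then $\overline\cF$ pulls back to a perfect complex on each stratum of a finite Zariski stratification, locally on $X$. Indeed, it suffices to stratify by the vanishing of the finitely many functions $f$ which are involved.

\begin{defn}
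A constructible $\cF$ is \emph{almost de Rham} if, for every classical point $x$, each cohomology sheaf of $\overline\cF_x$ is a direct sum of Tate twists of $C[\ell]$.
\end{defn}

If $\overline\cF=\cV\otimes\Lambda$, this says that all the semilinear $C$-representations $\cV_x$ have integral Sen weights. That is Fontaine's criterion for a $B_{\mathrm{dR}}^+$-representation to be almost de Rham~\cite{Fo}.

\section{The de Rham functor}\label{sec:DR}

\subsection{Definition}

Put $\mathbb B_n=\BdR^+/t^n$ and $\cP_n=\OB^+/\Fil^n$. For a $\cD_X$-module $\cM$, let
\[
\MM_n(\cM)=\ker\left(\nabla\colon\cM\otimes_{\cO}\cP_n\to\cM\otimes_{\cO}\cP_{n-1}\otimes_{\cO}\Omega^1\right).
\]
Suppose that $X$ is small, and work over $\tX$. Setting $u=0$ gives a ring map $s\colon\cO\to\mathbb B_n$. By Taylor's formula, the map
\[
\varphi(m)=\sum_{\beta\in\mathbb N^d}\partial^\beta m\otimes\frac{(-u)^\beta}{\beta!}
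\]
is $s$-semilinear and takes horizontal values, and
\begin{equation}\label{eq:taylor}
m\otimes1=\sum_\beta\frac{u^\beta}{\beta!}\,\varphi(\partial^\beta m).
\end{equation}
So $\varphi$ identifies $\cM\otimes_\cO\cP_n$ with $(\cM\otimes_{\cO,s}\mathbb B_n)\otimes_{\mathbb B_n}\cP_n$, where $\nabla$ acts on the second factor only. Since $\cP_n=\bigoplus_{|\beta|<n}\mathbb B_{n-|\beta|}u^\beta$, we obtain
\begin{equation}\label{eq:local}
\MM_n(\cM)|_{\tX}=\cM\otimes_{\cO,s}\mathbb B_n,\qquad\MM_n(\cM)\otimes_{\mathbb B_n}\cP_n=\cM\otimes_\cO\cP_n.
\end{equation}
In particular, $\cK_n:=\MM_n(\cD_X)\otimes\Lambda$ is a $\Bp^+$-$\cD_X$-bimodule. Over $\tX$, it is free over $\Bp^+/t^n$ with basis $\varphi(\partial^\beta)$. We have $\cK_n\otimes_{\cD_X}\cM=\MM_n(\cM)\otimes\Lambda$.

\begin{defn}
The \emph{de Rham functor} is
\[
\DR\colon\D(\cD_X)\to\Dh(\Bp^+),\qquad\cM\mapsto\Rlim_n\left(\cK_n\Lotimes_{\cD_X}\cM\right).
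\]
\end{defn}

We do not shift by $d$. To compute $\DR(\cM)/t^n$, represent $\cM$ by a K-flat complex of flat modules. Then $\cK_m\otimes_{\cD_X}\cM$ is termwise flat over $\mathbb B_m$. The kernels of $t^n$ on these complexes therefore form a pro-zero system in $m$, and we find
\begin{equation}\label{eq:reduction}
\DR(\cM)/t^n=\cK_n\Lotimes_{\cD_X}\cM,\qquad\overline{\DR(\cM)}=\OL\Lotimes_\cO\cM.
\end{equation}

\subsection{Reconstruction}

Let $X=\Sp A$ be small and put $D_A=\cD_X(X)$. By Tate acyclicity, the exact functor $M\mapsto\widetilde M=\cO\otimes_AM$ embeds $\D^b(D_A)$ fully faithfully into $\D(\cD_X)$. We write $\DR(M)$ for $\DR(\widetilde M)$.

By~\eqref{eq:reduction}, the functor $\DR\colon\D(D_A)\to\Dh(\Bp^+)$ preserves colimits. Its right adjoint is the \emph{reconstruction functor}
\[
\Rec(\cF)=\RHom_{\Bp^+}(\DR(\cD_X),\cF).
\]
The reduction $\OL\Lotimes_A\Rec(\cF)\to\overline\cF$ of the counit is adjoint to an $A$-linear map
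\[
\epsilon_\cF\colon\Rec(\cF)\to\RG(X,\overline\cF).
\]
Explicitly, $\epsilon_\cF$ reduces a morphism modulo $t$ and evaluates it at $1\in\cD_X$.

\begin{prop}\label{prop:rec}
Let $X=\Sp A$ be small. The functor $\DR\colon\D^b(D_A)\to\Dh(\Bp^+)$ is fully faithful. If $\cF$ is complete and $\overline\cF\cong\OL\Lotimes_AN$ with $N\in\D^b(A)$, then $\cF\cong\DR(M)$ for some $M$ whose underlying complex of $A$-modules is $N$.
\end{prop}

\begin{proof}
We show that $\epsilon_\cF$ is an isomorphism for such an $\cF$. Unlabelled derived tensor products in this proof are over $\BdR^+$. By~\eqref{eq:local} and~\eqref{eq:reduction},
\[
\cP_n\Lotimes\DR(\cD_X)=\cD_X\otimes_\cO\cP_n\otimes\Lambda.
\]
These sheaves have the compatible global sections $1$. Evaluation at them defines a map
\[
\mathrm R\mathcal Hom_{\Bp^+}(\DR(\cD_X),\cF)\to\Rlim_n\left(\cP_n\Lotimes\cF\right).
\]
Over $\tX$, the object $\DR(\cD_X)$ is the completion of the free module on the $\varphi(\partial^\beta)$. By~\eqref{eq:taylor}, our map becomes the projection
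\[
\prod_\beta\cF\to\Rlim_n\bigoplus_{|\beta|<n}\cF/t^{n-|\beta|}.
\]
This is an isomorphism because $\cF$ is complete. Hence $\Rec(\cF)=\Rlim\RG(X,\cP_n\Lotimes\cF)$, and $\epsilon_\cF$ is the projection to the term $n=1$. The fibre of the $n$th transition map is $\RG(X,\gr^n\OB^+\otimes_{\Oh}\overline\cF)$, which vanishes by Lemma~\ref{lem:coh}(iii). So $\epsilon_\cF$ is an isomorphism.

By Lemma~\ref{lem:coh}(ii), we get $\Rec(\cF)\cong N$ over $A$. The counit $\DR(\Rec(\cF))\to\cF$ is then an isomorphism modulo $t$, hence an isomorphism. For $M\in\D^b(D_A)$, the composite of the unit with $\epsilon_{\DR(M)}$ is the isomorphism $M\to\RG(X,\OL\Lotimes_AM)$. So the unit is an isomorphism as well.
\end{proof}

\begin{cor}\label{cor:ff}
For any $X$, any $\cM,\cN\in\D^b_\hol(\cD_X)$ and any $n\geq0$,
\[
\RHom_{\cD_X}(\cM,\cN)\isomap\RHom_{\Bp^+}(\DR(\cM),\DR(\cN)(-n)).
\]
\end{cor}

\begin{proof}
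Both sides are the derived sections of complexes of sheaves on $X$. It thus suffices to treat the small affinoids on which $\cM=\widetilde M$ and $\cN=\widetilde N$, since these form a basis. The case $n=0$ is Proposition~\ref{prop:rec}. For $n>0$, the cone of $\DR(N)(1-n)\to\DR(N)(-n)$ is $\OL(-n)\Lotimes_AN$. By adjunction and Lemma~\ref{lem:coh}(ii),
\[
\RHom_{\Bp^+}\left(\DR(M),\OL(-n)\Lotimes_AN\right)=\RHom_A\left(M,\RG(X,\OL(-n)\Lotimes_AN)\right)=0.\qedhere
\]
\end{proof}

\section{Vector bundles with poles}\label{sec:poles}

In this section we prove Theorem~\ref{thm:B}. Fix $X=\Sp A$, $f$ and $\cV$ as in its statement, and scale $f$ so that $|f|_{\sup}\leq1$.

\subsection{Normalised traces}

The module $P=\cV(\tX)$ is finite projective over $R[1/f]$, and $\cV|_{\tX}=P\otimes_R\Oh$. Choose finitely many $e_i\in P$ and $e_i^*\in P^\vee$ such that $v=\sum_ie_i^*(v)e_i$ for all $v\in P$. The orbit map of $e_i$ is a section of $\cV$ over $\tX\times\Delta$. Therefore
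\begin{equation}\label{eq:orbit}
\left(\sigma\mapsto e_j^*(\sigma e_i)\right)\in C(\Delta,R)[1/f].
\end{equation}

Let $U=\{f\neq0\}$. It is the union of the affinoids $U_m=\{|f|\geq|p|^m\}$, and we write $\widetilde U_m$ for their preimages in $\tX$. The restriction of $\cV$ to $U$ is a vector bundle, of constant rank $r$ since $U$ is connected. By (P3), there is a vector bundle $\cH$ on $U_K$ with a unipotent action of $\Delta$ such that
\[
\cV(\widetilde U_m)=\widehat{\bigoplus}_\alpha T^\alpha\,\cH(U_{m,K})\qquad\text{for all }m.
\]
Put $\cV(\widetilde U)=\varprojlim_m\cV(\widetilde U_m)$. This module contains $P$, since $R[1/f]\subseteq\varprojlim_m\Oh(\widetilde U_m)$. Each $v\in\cV(\widetilde U)$ has an expansion
\[
v=\sum_\alpha T^\alpha\tau_\alpha(v),\qquad\tau_\alpha(v)\in\cH(U_K).
\]
A priori, the coefficients $\tau_\alpha(v)$ of an element $v\in P$ could have essential singularities along $f=0$. The main point is that they do not.

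\begin{prop}\label{prop:moderate}
$\tau_\alpha(P)\subseteq P$ for all $\alpha$.
\end{prop}

We prove Proposition~\ref{prop:moderate} after two lemmas. For quantities depending on a point $z\in U(C)$, we write $a\lesssim b$ if $a\leq c|f(z)|^{-N}b$ with constants $c$ and $N$ independent of $z$.

\begin{lem}\label{lem:disc}
For every $z\in U(C)$, there are a closed polydisc $\mathbb D$ over $C$ and a map $\mathbb D\to X_K$ through $z$ with the following properties. Let $F$ be the completion of $\operatorname{Frac}\cO(\mathbb D)$ for the Gauss norm. On
\[
B:=R\widehat\otimes_{A_K}F=\widehat{\bigoplus}_\alpha FT^\alpha,
\]
let $|\cdot|$ be the spectral norm and let $\|\cdot\|_0$ be the maximum of the norms of the coefficients. Then:
\begin{itemize}
\item[(i)] $|f|$ is constant on $\mathbb D$;
\item[(ii)] $B$ is a finite product of complete valued fields, and the group generated by the $\gamma_i$ permutes the factors transitively;
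\item[(iii)] $|a|\leq\|a\|_0\lesssim|a|$, uniformly in $a\in B$.
\end{itemize}
\end{lem}

\begin{proof}
There is a $\rho\in(0,1)$ such that, for every $z\in X(C)$, the toric chart has a section through $z$ over the closed polydisc of radius $\rho$ about $T(z)$. To see this, present $A$ over the torus by equations with invertible Jacobian and apply Newton's method. Let $m$ be minimal with $|p|^m<\rho|f(z)|$, so that $p^m\lesssim1$. Let $\mathbb D$ be the polydisc $\{|S_i-1|\leq|p|\}$. Map it to $X_K$ by composing $T_i=T_i(z)S_i^{p^m}$ with the section. We have $|T_i-T_i(z)|\leq|p|^m$ on $\mathbb D$. Since $|f|_{\sup}\leq1$, this gives $|f-f(z)|<|f(z)|$, and (i) follows.

Consider $F_n=F[S_1^{1/p^n},\dots,S_d^{1/p^n}]$, and set
\[
w_i=(S_i^{1/p^n}-1)/p^{1/p^n},\qquad s_i=(S_i-1)/p.
\]
Expanding $(1+p^{1/p^n}w_i)^{p^n}=S_i$ gives a monic equation for $w_i$ whose reduction is $\overline w_i^{\,p^n}=\overline s_i$. The residue field of $F$ is the rational function field in the $\overline s_i$. Hence $F_n$ is a field, and the monomials $w^j$ with $0\leq j_i<p^n$ are an orthonormal basis. The products $\prod_i(S_i^{1/p^n}-1)^{j_i}$ are therefore orthogonal, with norms between $p^{-d}$ and $1$. They span the same $\ZZ$-module as the monomials $S^{j/p^n}$. So the coefficients of any $a\in F_n$ in the basis $S^{j/p^n}$ have norm at most $p^d|a|$.

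The subalgebra $F[T^{1/p^m}]$ of $B$ is a product of $p^{md}$ copies of $F$, which the $\gamma_i$ permute transitively. Its primitive idempotents $\varepsilon$ satisfy $\|\varepsilon\|_0\leq p^{md}$. On the factor defined by $\varepsilon$, the element $T_i^{1/p^m}$ equals $S_i$ times a constant of norm one. Thus $\varepsilon F[T^{1/p^{m+n}}]\cong F_n$, and each $S^{j/p^n}$ corresponds to $\varepsilon$ times a monomial in $T$ and a constant of norm one. It follows that
\[
|a|\leq\|a\|_0\leq p^{(m+1)d}|a|\qquad\text{for all }a\in F[T^{1/p^\infty}].
\]
Completing gives (ii) and (iii).
\end{proof}

\begin{lem}\label{lem:ax}
Let $B$ be as in Lemma~\ref{lem:disc}. Let $H$ be an $F$-vector space of dimension $r$ on which the $\gamma_i$ act by commuting unipotent operators. Let $\|\cdot\|$ be a norm on $B\otimes_FH$ which is the maximum of non-Archimedean vector space norms over the field factors of $B$. Suppose that $\lambda\geq p$ satisfies
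\[
\|a\|_0\leq\lambda|a|,\qquad\|\sigma v\|\leq\lambda\|v\|
\]
for all $a\in B$, all $v\in B\otimes_FH$ and all $\sigma$ in the group generated by the $\gamma_i$. Then $H$ has a basis $v_1,\dots,v_r$ such that $(\gamma_i-1)v_j\in\sum_{l<j}Fv_l$ and
\begin{equation}\label{eq:orth}
\max_j|a_j|\,\|v_j\|\leq\lambda^{c}\Big\|\sum_ja_jv_j\Big\|\qquad\text{for all }a_j\in B.
\end{equation}
The constant $c$ depends only on $r$.
\end{lem}

\begin{proof}
Write $a\preceq b$ if $a\leq\lambda^cb$ for some $c$ depending only on $r$. Choose an invariant vector $v_1\neq0$ in $H$. By transitivity, the norms of its components differ by factors of at most $\lambda$. Hence
\begin{equation}\label{eq:rankone}
|a|\,\|v_1\|\leq\lambda\|av_1\|\qquad\text{for all }a\in B.
\end{equation}
The quotient norm on $B\otimes_F(H/Fv_1)$ again satisfies the hypotheses. By induction on $r$, the space $H/Fv_1$ has a basis $\overline v_2,\dots,\overline v_r$ as in the statement. We construct lifts $v_j\in H$ with $\|v_j\|\preceq\|\overline v_j\|$, one after another.

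Suppose that $v_2,\dots,v_{j-1}$ have been found. Then $v_1,\dots,v_{j-1}$ satisfy an inequality of the form~\eqref{eq:orth}. Indeed, let $w=\sum_{l<j}a_lv_l$. Passing to the quotient gives $|a_l|\|v_l\|\preceq\|w\|$ for $l\geq2$. So $\|a_1v_1\|\preceq\|w\|$, and~\eqref{eq:rankone} applies.

Take any lift $v\in H$ of $\overline v_j$, and choose $y\in B$ with $\|v+yv_1\|\leq2\|\overline v_j\|$. Moving the constant coefficient of $y$ into $v$, we may assume that this coefficient is zero. There are $c_{il}\in F$ such that
\[
(\gamma_i-1)(v+yv_1)=\left(c_{i1}+(\gamma_i-1)y\right)v_1+\sum_{1<l<j}c_{il}v_l.
\]
The left-hand side has norm $\preceq\|\overline v_j\|$. By the previous paragraph,
\[
\|(\gamma_i-1)y\|_0\,\|v_1\|\leq\|c_{i1}+(\gamma_i-1)y\|_0\,\|v_1\|\preceq\|\overline v_j\|.
\]
A non-trivial $p$-power root of unity $\zeta$ satisfies $|\zeta-1|\geq|p|$. Since $y$ has no constant term, $\|y\|_0\leq p\max_i\|(\gamma_i-1)y\|_0$. Thus $\|yv_1\|\preceq\|\overline v_j\|$, and so $\|v\|\preceq\|\overline v_j\|$. Put $v_j=v$. Once all the lifts are found, the previous paragraph gives~\eqref{eq:orth}.
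\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moderate}]
Fix $v\in P$ and an index $j$. Write
\[
a:=e_j^*(\tau_\alpha v)=\sum_\beta a_\beta T^\beta,\qquad a_\beta\in\cO(U_K).
\]
It suffices to prove $a\in R[1/f]$.

Let $z\in U(C)$ and apply Lemma~\ref{lem:disc}. By (i), the disc $\mathbb D$ maps into some $U_{m,K}$. Hence $P\otimes_RB=B\otimes_FH$, where $H$ is the pullback of $\cH$ to $F$. Give this module the norm $\|w\|=\max_i|e_i^*(w)|$. We have
\[
e_l^*(\sigma w)=\sum_i\sigma(e_i^*(w))\,e_l^*(\sigma e_i).
\]
So~\eqref{eq:orbit} shows that $\|\sigma w\|\lesssim\|w\|$, uniformly in $\sigma$ and $w$. Lemma~\ref{lem:ax} therefore applies with some $\lambda\lesssim1$. Write $v=\sum_lb_lv_l$ in the basis which it provides. Then $\tau_\alpha v=\sum_lb_{l,\alpha}v_l$, where $b_{l,\alpha}\in F$ is the coefficient of $T^\alpha$ in $b_l$. Consequently
\[
\sup_\beta|a_\beta(z)|\leq\|a\|_0\lesssim\|\tau_\alpha v\|\leq\max_l\|b_l\|_0\|v_l\|\lesssim\|v\|\lesssim1.
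\]
The last inequality holds because $e_i^*(v)\in R[1/f]$ for all $i$.

Thus there is a single $N$ such that every $f^Na_\beta$ is bounded on $U_K$. The Riemann extension theorem~\cite{Ba} states that a bounded analytic function on the complement of a hypersurface in a normal rigid space extends. So $f^Na_\beta\in A_K$. These functions tend to zero on each $U_{m,K}$. For large $m$, this affinoid contains the Shilov boundary of $X_K$, so they tend to zero in $A_K$. Therefore $f^Na\in R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Put $H_0=P\cap\cH(U_K)$. It is a $\Delta$-stable $A_K[1/f]$-module, and it contains every $\tau_\alpha(P)$ by Proposition~\ref{prop:moderate}. Define $H_0'\subseteq P^\vee$ in the same way from the dual bundle. The pairing of $H_0'$ with $H_0$ takes values in $R[1/f]\cap\cO(U_K)=A_K[1/f]$.

Let $\fm$ be a maximal ideal of $A_K[1/f]$, that is, a classical point of $U_K$. Since the $e_i$ generate $P$, their coefficients $\tau_\alpha(e_i)$ span the fibre of $\cH$ at $\fm$. The same holds for the dual. So we can choose $h_1,\dots,h_r\in H_0$ and $h_1',\dots,h_r'\in H_0'$ such that the determinant $g$ of the matrix $\Phi=(h_i'(h_j))$ is not in $\fm$. As $\cH$ has rank $r$, Cramer's rule
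\[
gv=\sum_{i,j}h_i\operatorname{adj}(\Phi)_{ij}\,h_j'(v)
\]
holds for all $v\in\cV(\widetilde U)$. Hence $h_1,\dots,h_r$ is a basis both of $P[1/g]$ over $R[1/fg]$ and of $H_0[1/g]$ over $A_K[1/fg]$. Varying $\fm$, we see that $H_0$ is finite projective and that $R\otimes_{A_K}H_0=P$.

Finally, $(\cV\otimes\OC)(\tX)=P[Y]$. For $h\in H_0$, define $\prod_i\gamma_i^{-Y_i}h\in P[Y]$ by the binomial series, which terminates. This element is fixed by the $\gamma_i$, hence by $\Delta$. We obtain a map $H_0\otimes_{A_K}\OC\to\cV\otimes\OC$ over $X_K$. Over $\tX$, it is a unipotent automorphism of $H_0\otimes_{A_K}\Oh[Y]$. So it is an isomorphism, and (P2) gives $H(\cV)=H_0$.\qed

\section{The fibrewise criterion}\label{sec:fibres}

Throughout this section, $X=\Sp A$ is small.

\begin{defn}
A complex $N\in\D^b(A)$ is \emph{$A$-constructible} if, for every prime $\fp\subset A$, there is a $g\notin\fp$ such that $N\Lotimes_A(A/\fp)[1/g]$ is perfect over $(A/\fp)[1/g]$.
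\end{defn}

Such complexes form a thick subcategory, which is stable under derived base change between small affinoids. Let $\mathcal T\subseteq\D(\OL)$ be the thick subcategory generated by the sheaves $\cV\otimes\Lambda$, for meromorphic bundles $\cV$.

\begin{thm}\label{thm:fibres}
Let $\cG\in\mathcal T$. Suppose that, for every classical point $x$, the cohomology sheaves of $\cG_x$ are direct sums of Tate twists of $C[\ell]$. Then $\cG$ is a finite extension of objects $\OL(n)\Lotimes_AN$, with $n\in\ZZ$ and $N$ $A$-constructible.
\end{thm}

For $\cG\in\D(\OL)$, put
\[
\bH(\cG)=\RG(X_K,\cG\otimes_{\Oh}\OC),\qquad\bN_n(\cG)=\RG(X,\cG\otimes_{\Oh}\OC(-n)).
\]
We deduce Theorem~\ref{thm:fibres} from the following Hodge--Tate decomposition.

\begin{prop}\label{prop:HT}
Let $\cG$ be as in Theorem~\ref{thm:fibres}. The complexes $\bN_n(\cG)$ are $A$-constructible, almost all of them vanish, and
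\begin{equation}\label{eq:HT}
\bigoplus_n\OCL(n)\Lotimes_A\bN_n(\cG)\isomap\cG\otimes_{\Oh}\OC.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
The objects which satisfy the conclusion of Proposition~\ref{prop:HT} are closed under cones. By Lemma~\ref{lem:coh}(i), they include $\OL(b)\Lotimes_AN$ for $A$-constructible $N$. For this object, $\bN_b=N$ and the other $\bN_n$ vanish. We prove the theorem for every $\cG$ in this class, by induction on the number of non-zero $\bN_n(\cG)$.

If all of them vanish, then $\cG\otimes\OC=0$, so $\cG=0$. Otherwise let $b$ be maximal with $\bN_b(\cG)\neq0$. The resolution~\eqref{eq:higgs} shows that $\RG(X,\cG(-b))=\bN_b(\cG)$. We obtain a map $\OL(b)\Lotimes_A\bN_b(\cG)\to\cG$ which induces an isomorphism on $\bN_b$. The induction hypothesis applies to its cone.
\end{proof}

Proposition~\ref{prop:HT} may be checked after a finite Galois extension $k'/k$, which replaces $\bN_n(\cG)$ by $\bN_n(\cG)\otimes_kk'$. For the rest of this section, we may therefore assume that $k(\mu_{p^\infty})/k$ is a totally ramified $\ZZ_p$-extension. Fix a topological generator $\gamma$ of $\Gamma$.

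\subsection{Semilinear modules over $A_K$}

Call an $A_K$-module with a bijective semilinear action of $\gamma$ \emph{ind-finite} if it is countably generated, and each element lies in a finite submodule stable under $\gamma^{\pm1}$. Since $A_K$ is noetherian, this class is closed under stable submodules, quotients, extensions and countable direct sums.

\begin{lem}\label{lem:finite}
Let $L$ be a finite $A_K$-module with a continuous semilinear action of $\Gamma$. Then the kernel and the cokernel of $\gamma-1$ on $L$ are finite $A$-modules.
\end{lem}

\begin{proof}
Let $k_m$ be the fixed field of $\gamma^{p^m}$. By Tate~\cite[\S3.1]{Ta}, there are stable decompositions $K=k_m\oplus K_m^\perp$ and a constant $c$, independent of $m$, which bounds both the projections and the inverse of $\gamma^{p^m}-1$ on $K_m^\perp$.

Choose a surjection $A_K^s\to L$. By continuity and the open mapping theorem, for large $m$ the action of $\gamma^{p^m}$ lifts to an operator $\Psi\gamma^{p^m}$ on $A_K^s$, where $\Psi$ is a matrix with $\|\Psi-1\|<c^{-2}$. On $(A\widehat\otimes K_m^\perp)^s$, the composite of $\Psi\gamma^{p^m}-1$ with the projection is then bijective. So $(A\otimes k_m)^s$ surjects onto $L/(\gamma^{p^m}-1)$. In particular, $L/(\gamma-1)$ is finite over $A$.

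For the kernel, choose finitely many invariant generators of $A_KL^\Gamma$. They give an equivariant exact sequence $0\to L'\to A_K^s\to A_KL^\Gamma\to0$. The cokernel of $A^s\to L^\Gamma$ embeds into $L'/(\gamma-1)$, which is finite by the above.
\end{proof}

The next lemma is a standard instance of Galois descent.

\begin{lem}\label{lem:ideal}
Let $B$ be an affinoid $k$-algebra. Every non-zero $\gamma^{\pm1}$-stable ideal of $B_K$ contains a non-zero element of $B$.
\end{lem}

\begin{proof}
It suffices to show that a stable ideal $\mathfrak a$ of a Tate algebra $K\langle y\rangle$ is generated by elements of $k\langle y\rangle$. By the construction of orthonormal bases of ideals in~\cite[\S2.3]{Bo}, the closed span of a suitable set of monomials is a topological complement of $\mathfrak a$. This complement is stable, so the projection onto $\mathfrak a$ commutes with $\gamma$. The projections of the monomials thus lie in $k\langle y\rangle$, and they span a dense subspace of $\mathfrak a$. Since ideals are closed, they generate $\mathfrak a$.
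\end{proof}

\begin{lem}\label{lem:nakayama}
Let $Q$ be a bounded complex of $A_K$-modules with a bijective semilinear action of $\gamma$, and suppose that its cohomology is ind-finite. If $Q\Lotimes_Ak(x)=0$ for all classical points $x\in X$, then $Q=0$.
\end{lem}

\begin{proof}
Suppose $Q\neq0$. Choose an ideal $\fp\subset A$ which is maximal subject to $Q\Lotimes_AA/\fp\neq0$. It is prime, as one sees from a prime filtration of $A/\fp$. By hypothesis, $B=A/\fp$ has positive dimension. By maximality, every non-zero element of $B$ acts invertibly on $Q\Lotimes_AB$. Let $E$ be a non-zero cohomology module of this complex. It is ind-finite, since $B$ is a perfect $A$-module.

Write $E$ as the union of stable finite $B_K$-submodules $0=E_0\subseteq E_1\subseteq\cdots$. The first non-zero Fitting ideal of $E_i/E_{i-1}$ is stable. By Lemma~\ref{lem:ideal}, it contains some $b_i\in B\setminus\{0\}$. Then $(E_i/E_{i-1})[1/b_i]$ is projective of constant rank over $B_K[1/b_i]$. Inverting all the $b_i$ does not change $E$. So $E$ is a direct sum of projective modules of constant rank over $B_K[1/b_1,1/b_2,\dots]$, and one of these ranks is positive.

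There is a classical point $x\in\Sp B$ at which no $b_i$ vanishes. Indeed, choose a Noether normalisation $k\langle y_1,\dots,y_e\rangle\subseteq B$. Each $b_i$ divides a non-zero element of this subring, whose zero set in $(k^\circ)^e$ is closed and nowhere dense. By Baire's theorem, some point of $(k^\circ)^e$ avoids all these sets, and we let $x$ lie above it. Then $E/\fm_xE\neq0$. But $\fm_x$ contains a non-zero element of $B$, which acts invertibly on $E$. This is a contradiction.
\end{proof}

\subsection{Proof of the Hodge--Tate decomposition}

The complex $\bH(\cG)$ is naturally a complex of $A_K[\ell]$-modules with a semilinear action of $\gamma$.

\begin{lem}\label{lem:T}
Let $\cG\in\mathcal T$. Then $\bH(\cG)$ is bounded, and the following hold.
\begin{itemize}
\item[(i)] $\OC\Lotimes_{A_K}\bH(\cG)\cong\cG\otimes\OC$ over $X_K$.
\item[(ii)] $\bH(\cG)\Lotimes_Ak(x)\cong\RG(x_K,\cG_x)$ for all classical points $x$.
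\item[(iii)] $\bN_n(\cG)\cong\fib\left(\gamma-\chi(\gamma)^n\colon\bH(\cG)\to\bH(\cG)\right)$.
\item[(iv)] The cohomology of $\bH(\cG)$ is ind-finite, and that of $\bN_n(\cG)$ is countably generated over $A$.
\item[(v)] For every prime $\fp\subset A$, there is a $g\notin\fp$ such that $\bH(\cG)\Lotimes_A(A/\fp)[1/g]$ is perfect over $(A/\fp)_K[1/g][\ell]$.
\end{itemize}
\end{lem}

\begin{proof}
The maps in (i)--(iii) are the natural ones. For (ii), one uses the map from the pullback of $\OC$ to the sheaf $\OC=\Oh$ of $x_{\proet}$. Each assertion is stable under cones and summands, so we may take $\cG=\cV\otimes\Lambda$. By Theorem~\ref{thm:B} and (P2), we have $\bH(\cG)=H(\cV)[\ell]$. This gives (i) and (v). Pulling (i) back to $x$ gives (ii).

For the same reasons, $\RG(X_K\times\Gamma^q,\cV\otimes\OC)=H(\cV)\otimes_{A_K}C(\Gamma^q,A_K)$. Let $L_0$ be a finite $A_K$-submodule of $H(\cV)$ with $L_0[1/f]=H(\cV)$. The case $q=1$ shows that each orbit map lies in $C(\Gamma,f^{-N}L_0)$ for some $N$. So $L=\sum_{\sigma\in\Gamma}\sigma L_0$ is a finite $A_K$-module on which $\Gamma$ acts continuously. Hence $H(\cV)[\ell]$ is the union of the finite modules $L_i=\bigoplus_{j\leq i}f^{-i}L\ell^j$, each with a continuous action. The \v Cech complex of $X_K\to X$ now gives
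\[
\bN_n(\cG)=\varinjlim_i\RG_{\mathrm{cont}}(\Gamma,L_i(-n)).
\]
This proves (iii), and (iv) follows from Lemma~\ref{lem:finite}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:HT}]
Let $Q$ be the cone of the equivariant map
\begin{equation}\label{eq:c}
\bigoplus_nA_K[\ell](n)\otimes_A\bN_n(\cG)\to\bH(\cG).
\end{equation}
By Lemma~\ref{lem:T}(iii) and (iv), it is bounded with ind-finite cohomology.

Let $x$ be a classical point. By Lemma~\ref{lem:T}(ii) and (iii), the derived base change of~\eqref{eq:c} to $k(x)$ is the map
\[
\bigoplus_nK[\ell](n)\otimes_k\fib\left(\gamma-\chi(\gamma)^n\mid E\right)\to E,\qquad E=\RG(x_K,\cG_x).
\]
By hypothesis, the cohomology modules of $E$ are direct sums of modules $k(x)\otimes_kK[\ell](m)$. For each of these, the displayed map is an isomorphism, by Lemma~\ref{lem:coh}(i) for a point. Hence it is an isomorphism for $E$. Lemma~\ref{lem:nakayama} now gives $Q=0$. Together with Lemma~\ref{lem:T}(i), this proves~\eqref{eq:HT}.

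Let $\fp$ and $g$ be as in Lemma~\ref{lem:T}(v). After base change to $(A/\fp)[1/g]$, the direct sum in~\eqref{eq:c} is perfect. So each summand is perfect, and almost all of them are zero. The map $A\to A_K[\ell]$ is faithfully flat. Thus the complexes $\bN_n(\cG)\Lotimes_A(A/\fp)[1/g]$ are perfect, and almost all of them are zero. In particular, each $\bN_n(\cG)$ is $A$-constructible. By noetherian induction, finitely many of the subschemes $\Spec(A/\fp)[1/g]$ cover $\Spec A$. A complex over a noetherian ring vanishes if its derived fibres at all primes vanish. So almost all $\bN_n(\cG)$ are zero.
\end{proof}

\section{Proof of the equivalence}\label{sec:proof}

\subsection{Changing the lattice}

Now $X$ is again arbitrary. Say that $\cG\in\D(\OL)$ \emph{has weights in $[a,b]$} if $X$ is covered by small affinoids $\Sp A$ on which $\cG$ is a finite extension of objects $\OL(n)\Lotimes_AN$, with $a\leq n\leq b$ and $N$ $A$-constructible.

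\begin{lem}\label{lem:lattice}
Let $\cF$ be complete, and suppose that $\overline\cF$ has weights in $[a,b]$, where $a<b$. Then $\cF$ is isogenous to a complete $\cF'$ such that $\overline{\cF'}$ has weights in $[a+1,b]$.
\end{lem}

\begin{proof}
For $\cG\in\D(\OL)$, define a functorial triangle
\[
\cG^{b}:=\OL(b)\Lotimes_\cO\mathrm R\nu_*\cG(-b)\longrightarrow\cG\longrightarrow\cG^{<b}.
\]
Let $\cG=\OL(n)\Lotimes_AN$. By Lemma~\ref{lem:coh}(ii) on small subdomains, $\cG^b=\cG$ if $n=b$, and $\cG^b=0$ if $n<b$. Now take $\cG=\overline\cF$. By exactness, $\cG^b$ has weights in $[b,b]$, and $\cG^{<b}$ has weights in $[a,b-1]$.

Let $\cF'$ be the fibre of the composite $\cF\to\cG\to\cG^{<b}$ in $\D(\Bp^+)$. It is complete, and $\cF'\to\cF$ is an isogeny because $t$ kills $\cG^{<b}$. Its reduction is the fibre of $\cG\to\cG^{<b}\Lotimes_{\Bp^+}\OL$. There is a triangle
\[
\cG^{<b}(1)[1]\to\cG^{<b}\Lotimes_{\Bp^+}\OL\to\cG^{<b}
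\]
in $\D(\OL)$, and the resulting composite $\cG\to\cG^{<b}$ is the given map. The octahedral axiom yields a triangle $\cG^{<b}(1)\to\overline{\cF'}\to\cG^b$. Its outer terms have weights in $[a+1,b]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

First we check that $\DR$ takes values in the almost de Rham constructible complexes. Let $\cM\in\D^b_\hol(\cD_X)$. Locally, $\cM=\widetilde M$, and Proposition~\ref{prop:hol} shows that $M$ lies in the thick subcategory generated by meromorphic connections $E$. By~\eqref{eq:reduction}, each $\DR(E)$ is a meromorphic local system, with $\cV=\Oh\otimes_AE$. So $\DR(\cM)$ is constructible. The fibre of its reduction at $x$ is $C[\ell]\otimes_{k(x)}(k(x)\Lotimes_AM)$. So $\DR(\cM)$ is almost de Rham.

Full faithfulness follows from Corollary~\ref{cor:ff} and~\eqref{eq:isogeny}.

Now let $\cF$ be constructible and almost de Rham. Locally, $\overline\cF$ lies in $\mathcal T$. By Theorem~\ref{thm:fibres} and quasi-compactness, $\overline\cF$ has weights in some interval $[a,b]$. Apply Lemma~\ref{lem:lattice} repeatedly, and then twist by $-b$. This replaces $\cF$ by an isogenous complete object whose reduction has weights in $[0,0]$.

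Let $W=\Sp A$ be a small affinoid on which $\overline\cF$ is a finite extension of objects $\OL\Lotimes_AN_i$, with each $N_i$ $A$-constructible. By Lemma~\ref{lem:coh}(ii), the complex $N=\RG(W,\overline\cF)$ is a finite extension of the $N_i$, and $\overline\cF|_W=\OL\Lotimes_AN$. Proposition~\ref{prop:rec} gives $\cF|_W\cong\DR(M)$, where $M\in\D^b(D_A)$ is $A$-constructible. By Proposition~\ref{prop:hol}, the cohomology of $M$ is holonomic.

So $\cF$ lies locally in the image of $\DR\colon\D^b_\hol(\cD)\to\Dh(\Bp^+)$. Both categories form sheaves of $\infty$-categories on the quasi-compact open subsets of $X$, and $\DR$ is fully faithful on each such subset by Corollary~\ref{cor:ff}. The local preimages therefore glue to an object $\cM\in\D^b_\hol(\cD_X)$ with $\DR(\cM)\cong\cF$.\qed

\subsection{Consequences}

\begin{cor}\label{cor:hilbert}
Let $X=\Sp A$ be small and $0\neq f\in A$. The de Rham functor is an equivalence between finite projective $A[1/f]$-modules with an integrable connection and almost de Rham meromorphic local systems with poles along $f$, up to isogeny.
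\end{cor}

\begin{proof}
Let $\cF$ be such a local system. Then $\bH(\overline\cF)$ is finite projective over $A_K[1/f][\ell]$. Since~\eqref{eq:c} is an isomorphism, the $\bN_n(\overline\cF)$ are finite projective $A[1/f]$-modules in degree zero. The complex $M$ produced in the proof of Theorem~\ref{thm:A} is a finite extension of them. The remaining assertions are part of Theorem~\ref{thm:A}.
\end{proof}

On the complete side, we use the completed derived tensor product $\widehat\otimes$ and the completed derived pullback $g^*$.

\begin{cor}\label{cor:complements}
Let $\cM,\cN\in\D^b_\hol(\cD_X)$, and let $g\colon Y\to X$ be a map of smooth varieties.
\begin{itemize}
\item[(i)] $\RG(X_{\proet},\DR(\cM))$ is the de Rham cohomology of $\cM$.
\item[(ii)] $\DR(\cM)\widehat\otimes\DR(\cN)\cong\DR(\cM\Lotimes_\cO\cN)$ and $g^*\DR(\cM)\cong\DR(\mathrm Lg^*\cM)$.
\item[(iii)] $\cM$ lies in degrees $\geq0$ if and only if, for all $j$, the set of classical points $x$ with $H^j(\overline{\DR(\cM)}_x)\neq0$ has dimension at most $d+j$.
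\end{itemize}
\end{cor}

\begin{proof}
Part (i) is Corollary~\ref{cor:ff} with first argument $\cO$. For (ii), apply the natural maps $\MM_n(\cM)\otimes\MM_n(\cN)\to\MM_n(\cM\otimes\cN)$ and $g^{-1}\MM_n(\cM)\to\MM_n(g^*\cM)$ to flat resolutions. The resulting maps are isomorphisms modulo $t$ by~\eqref{eq:reduction}.

For (iii), work locally with $\cM=\widetilde M$. The complex $M$ lies in degrees $\geq0$ if and only if, for all primes $\fp$, the same holds for
\[
\RHom_{A_\fp}(\kappa(\fp),M_\fp)=M\Lotimes_A\kappa(\fp)[-\operatorname{ht}\fp].
\]
Equivalently, $\dim A/\fp\leq d+j$ whenever $H^j(M\Lotimes_A\kappa(\fp))\neq0$. Since $M$ is $A$-constructible, these primes form a constructible subset of the Jacobson scheme $\Spec A$. Its dimension can therefore be read off from its closed points.
\end{proof}

By (ii) and Theorem~\ref{thm:A} for a point, the condition in (iii) only depends on the pullbacks of $\DR(\cM)$ to classical points, up to isogeny. It is the analogue of the cosupport condition for the middle perversity, and it determines the t-structure.

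\appendix

\section{Holonomic modules}\label{app}

Let $\Sp A$ be small. For $0\neq g\in A$, a module over $D_A[1/g]$ is \emph{holonomic} if it is finitely generated and its characteristic variety has dimension at most $d$. A $\cD_X$-module is holonomic if it is locally of the form $\widetilde M$ with $M$ holonomic over $D_A$. The category $\D^b_\hol(\cD_X)$ consists of the bounded complexes with holonomic cohomology. A \emph{meromorphic connection} is a finite projective $A[1/f]$-module with an integrable connection, for some $f\neq0$.

We use the following standard facts.
\begin{itemize}
\item[(H1)] Holonomic modules form a Serre subcategory. A holonomic $D_A[1/g]$-module is holonomic over $D_A$. This is the consequence of the Bernstein--Sato theory of Mebkhout--Narv\'aez-Macarro~\cite[\S3]{MN}; see also~\cite[Proposition 3.1.7]{HTT}.
\item[(H2)] Let $\fp$ be a prime of height $c$, and let $g\notin\fp$ be such that $B=(A/\fp)[1/g]$ is regular. By Kashiwara's equivalence, each $D_A[1/g]$-module supported on $V(\fp)$ has the form $i_+E$, for a $B$-module $E$ with integrable connection, and $B\Lotimes_Ai_+E=E[c]$. If $E$ is finite over $B$, then $i_+E$ is holonomic. If $i_+E$ is holonomic, then $E$ becomes finite projective after a further localisation. For a meromorphic connection $E'$ over $A[1/g]$, the local cohomology is $\RG_\fp(E')=i_+(B\otimes_AE')[-c]$.
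\end{itemize}
The proofs of (H2) in~\cite[\S\S1.6, 1.7, 3.1]{HTT} are computations in coordinates, which apply unchanged to these rings.

The next result is a form of Bernstein's criterion, cf.~\cite[Theorem 3.3.1]{HTT}.

\begin{prop}\label{prop:hol}
For $M\in\D^b(D_A)$, the following are equivalent.
\begin{itemize}
\item[(a)] The cohomology of $M$ is holonomic.
\item[(b)] $M$ lies in the thick subcategory generated by the meromorphic connections.
\item[(c)] $M$ is $A$-constructible.
\end{itemize}
\end{prop}

\begin{proof}
(a)$\Rightarrow$(b). We may assume that $M$ is a non-zero module, and we argue by noetherian induction on its support $Z$. Let $\fp$ be a generic point of $Z$, of height $c$. By (H2), there is a $g\notin\fp$ such that $M[1/g]=i_+E$, with $E$ finite projective over $B=(A/\fp)[1/g]$.

By Noether normalisation, there is a map $A_0=k\langle y_1,\dots,y_{d-c}\rangle\to A$ such that $A_0\to A/\fp$ is finite and injective. Choose $0\neq h\in A_0$ which is divisible by $g$ in $A/\fp$, and such that $(A/\fp)[1/h]$ is \'etale over $A_0[1/h]$. Replace $g$ by $gh$, so that $B=(A/\fp)[1/h]$. Then $E$ is a finite projective $A_0[1/h]$-module with an integrable connection, and
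\[
E'=A[1/g]\otimes_{A_0[1/h]}E
\]
is a meromorphic connection. The diagonal idempotent of $B\otimes_{A_0[1/h]}B$ exhibits $E$ as a horizontal direct summand of $B\otimes_AE'$. So $M[1/g]$ is a direct summand of $\RG_\fp(E')[c]$. This local cohomology is computed by a finite \v Cech complex whose terms are direct sums of meromorphic connections. Hence $M[1/g]$ satisfies (b). The kernel and cokernel of $M\to M[1/g]$ are holonomic by (H1), and they are supported in $Z\cap V(g)$. The induction hypothesis applies to them.

(b)$\Rightarrow$(c). A finite projective $A[1/f]$-module is $A$-constructible.

(c)$\Rightarrow$(a). We use noetherian induction on a closed set $Z$ containing the support of the cohomology of $M$. Let $\fp$ be a generic point of $Z$, of height $c$. Choose $g\notin\fp$ vanishing on the other components of $Z$, such that $B=(A/\fp)[1/g]$ is regular and $B\Lotimes_AM$ is perfect. By (H2), we have $H^j(M)[1/g]=i_+E_j$ with $E_j=H^{j-c}(B\Lotimes_AM)$, which is finite over $B$. So $M[1/g]$ has holonomic cohomology, by (H2) and (H1). It is therefore $A$-constructible, by the implications already proved. The fibre of $M\to M[1/g]$ is then $A$-constructible and supported in $Z\cap V(g)$. Its cohomology is holonomic by induction, and (a) follows.
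\end{proof}

\begin{thebibliography}{DLLZ}

\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields: the Galois action}, J. Algebra \textbf{15} (1970).

\bibitem[Ba]{Ba} W. Bartenwerfer, \emph{Der erste Riemannsche Hebbarkeitssatz im nichtarchimedischen Fall}, J. Reine Angew. Math. \textbf{286/287} (1976).

\bibitem[Bh]{Bh} B. Bhatt, \emph{Algebraic geometry in mixed characteristic}, Proceedings of the ICM 2022.

\bibitem[Bo]{Bo} S. Bosch, \emph{Lectures on formal and rigid geometry}, Lecture Notes in Math. 2105, Springer, 2014.

\bibitem[DK]{DK} A. D'Agnolo and M. Kashiwara, \emph{Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Fo]{Fo} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque \textbf{295} (2004).

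\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{D-modules, perverse sheaves, and representation theory}, Progress in Math. 236, Birkh\"auser, 2008.

\bibitem[Ka]{Ka} M. Kashiwara, \emph{The Riemann--Hilbert problem for holonomic systems}, Publ. RIMS \textbf{20} (1984).

\bibitem[LS]{LS} B. Le Stum, \emph{Constructible isocrystals}, arXiv:1601.07046.

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Me]{Me} Z. Mebkhout, \emph{Une \'equivalence de cat\'egories} and \emph{Une autre \'equivalence de cat\'egories}, Compositio Math. \textbf{51} (1984).

\bibitem[MN]{MN} Z. Mebkhout and L. Narv\'aez-Macarro, \emph{La th\'eorie du polyn\^ome de Bernstein--Sato pour les alg\`ebres de Tate et de Dwork--Monsky--Washnitzer}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991).

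\bibitem[MW]{MW} Y. Min and Y. Wang, \emph{$p$-adic Simpson correspondence via prismatic crystals}, arXiv:2201.08030.

\bibitem[PS]{PS} F. Prosmans and J.-P. Schneiders, \emph{A topological reconstruction theorem for $\mathcal D^\infty$-modules}, Duke Math. J. \textbf{102} (2000).

\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, ibid. \textbf{4} (2016).

\bibitem[Ta]{Ta} J. Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[W1]{W1} F. Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor for coadmissible $\Dcap$-modules}, arXiv:2506.12601.

\bibitem[W2]{W2} F. Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor for filtered coherent $\cD$-modules}, arXiv:2609.24123.

\end{thebibliography}

\end{document}
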